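\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[hmargin=1.0in,vmargin=1.0in]{geometry}

\newcommand{\myparagraph}[1]{\smallskip\noindent{\textbf{#1}}}
\newcommand{\opt}{{\sf Opt}}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\clo}{\mathcal{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\BLP}{BLP}
\DeclareMathOperator{\sel}{sel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{Deciding the Power of Linear Programming for Valued CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
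A \emph{valued constraint satisfaction problem} (VCSP) asks for the minimum of a
sum of cost functions, all taken from a fixed \emph{language} on a finite
domain. The \emph{basic linear programming relaxation} (BLP) is known to be
exact for a language precisely when the language has symmetric fractional
polymorphisms of all arities. When infinite costs are allowed, it has been open
whether this condition is decidable, even for ordinary CSPs.

We prove that on a domain of size $d$ it is enough to check the arities up to
the \emph{largest prime not exceeding $d$}, and that this bound is optimal for
every $d$. From this result and its proof we obtain: (1) deciding whether BLP
solves a given language is \emph{EXPTIME-complete}, and takes polynomial time on
every fixed domain; (2) the conjecture of Brady and Mui on clones with symmetric
operations holds on all finite domains; (3) the question of Carvalho and Krokhin
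on obstructions to symmetric operations has a positive answer for idempotent
algebras.
\end{abstract}

\maketitle

\section{Introduction}

In a constraint satisfaction problem (CSP), values from a finite domain have to
be given to variables subject to a list of local constraints. The problem is
NP-complete, and a long line of work starting with Feder and Vardi~\cite{FV} has
studied what happens when the constraint relations come from a fixed language.
The complexity of every such problem is now known~\cite{Bulatov,ZhukJACM}, and
it is determined by the operations that preserve the language.

Valued constraint satisfaction problems (VCSPs) replace relations by cost
functions, whose sum is to be minimised. Costs are rational or infinite, so the
framework contains both CSPs (all costs are $0$ or $\infty$) and pure
optimisation problems (all costs are finite). Here too the complexity of every
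language is known~\cite{KO,KKR}.

A central algorithm for VCSPs is the \emph{basic linear programming relaxation}
(BLP). Thapper and \v{Z}ivn\'y~\cite{TZ} proved that BLP solves a language if
and only if the language has symmetric fractional polymorphisms of all arities.
This is an infinite list of conditions, and they pointed out that it gives no
way of testing a language. For finite-valued languages, Kolmogorov, Thapper, and
\v{Z}ivn\'y~\cite{KTZ} showed that arity two suffices. They also showed that
this fails once infinite costs are present. In that case no bound on the arity
has been known, and to our knowledge decidability has remained open even for
CSPs~\cite{CK,BM}.

\myparagraph{Contribution}
Our main result (Theorem~\ref{thm:main}) is a finite characterisation of the
power of BLP for all general-valued languages. Let $d\geq2$ be the size of the
domain and let $p$ be the largest prime with $p\leq d$. Then BLP solves a
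language if and only if it has symmetric fractional polymorphisms of arities
$2,\dots,p$. For no $d$ can $p$ be replaced by a smaller number
(Example~\ref{ex:cycle}). The theorem also identifies the only obstruction to
BLP: a group of automorphisms without a fixed point, acting on a quotient of a
subalgebra of the algebra associated with the language.

The main technical step is a fixed-point theorem for finite idempotent algebras
(Theorem~\ref{thm:fix}). It says that if this obstruction is absent from the
quotients of subalgebras, then it is also absent from the subalgebras of all
their finite products.

We then determine the complexity of testing a language
(Section~\ref{sec:meta}). Whether BLP solves a language of size $N$ can be
decided in time $N^{O(d)}$. The problem is EXPTIME-complete, and it is hard
already for CSPs with relations of arity at most three.

\myparagraph{Related work}
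The role of symmetric operations in LP rounding for CSPs was identified by Kun
et al.~\cite{Kun}. Carvalho and Krokhin~\cite{CK} showed that a finite algebra
lacks a symmetric term operation of some arity exactly when some finite member
of its variety has two automorphisms with no common fixed point. They asked
whether this member can be taken to be a quotient of a subalgebra, and observed
that any bound on the power needed to find it would give decidability. Brady and
Mui~\cite{BM} conjectured that a clone on $d$ elements with symmetric operations
of arities $1,\dots,d$ has symmetric operations of all arities, and proved this
for $d\leq4$. We answer the question for idempotent algebras and prove the
conjecture (Corollary~\ref{cor:alg}). Fixed-point-free actions of finite simple
groups also appear in the work of Meyer and Starke~\cite{MS} on primitive
positive constructions.

Our proof uses the absorption theory of Barto and Kozik~\cite{BK} and its
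refinement by Zhuk~\cite{ZhukStrong}, in the form given in~\cite{BBBKZ}. The
plan of shrinking an invariant relation by means of quotients and absorbing
subuniverses comes from the existence proofs for cyclic and weak near-unanimity
operations~\cite{BKMMN,BK,ZhukStrong}. The additional difficulty here is that
the stabiliser of a coordinate may permute the absorbing subuniverses of that
coordinate, so that none of them can be chosen invariantly. We overcome it by
using all of them at once, each on its own copy of the coordinate.

The complexity of recognising tractable languages was studied by Chen and
Larose~\cite{CL} for CSPs and by Kolmogorov~\cite{Kol} for VCSPs. For the more
general \emph{promise} CSPs, Larrauri~\cite{Lar} proved that solvability by BLP
is undecidable. Our result thus separates the two settings.

\section{Preliminaries}\label{sec:prelim}

A \emph{valued structure}, or \emph{language}, $A$ has a finite domain $D$ and
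finitely many cost functions $f:D^{ar(f)}\to\mathbb{Q}\cup\{\infty\}$. We write
$\dom f$ for the set of tuples of finite cost, and $\bar a[j]$ for the $j$th
entry of a tuple $\bar a$. A relation is identified with the cost function that
is $0$ on it and $\infty$ elsewhere.

An instance $I$ of VCSP$(A)$ has a finite set $X$ of variables and finitely many
constraints $(w_k,f_k,\bar x_k)$. Here $w_k$ is a positive rational, $f_k$ is a
cost function of $A$, and $\bar x_k\in X^{ar(f_k)}$. The \emph{measure} of a
solution $h:X\to D$ is $\sum_k w_kf_k(h(\bar x_k))$, and $\opt_A(I)$ is the
least measure of a solution.

\subsection{Fractional Polymorphisms}

An operation $g:D^m\to D$ is \emph{symmetric} if it is invariant under all
permutations of its arguments, \emph{cyclic} if it is invariant under their
cyclic shift, and \emph{idempotent} if $g(a,\dots,a)=a$ for all $a$. Operations
are applied to tuples coordinatewise. An $m$-ary \emph{fractional polymorphism}
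of $A$ is a probability distribution $\omega$ on $m$-ary operations such that
\begin{equation}\label{eq:fpol}
\sum_{g\in\supp(\omega)}\omega(g)\,f(g(\bar a_1,\dots,\bar a_m))\ \leq\
\frac1m\sum_{i=1}^m f(\bar a_i)
\end{equation}
for every cost function $f$ of $A$ and all $\bar a_1,\dots,\bar a_m\in\dom f$.
It is \emph{symmetric} (``totally symmetric'' in~\cite{TZ}) if its support
$\supp(\omega)$ consists of symmetric operations.

A \emph{clone} is a set of operations that contains the projections and is
closed under composition. The \emph{support clone} $\clo_A$ is the clone
generated by the supports of all fractional polymorphisms of $A$. The next lemma
is standard (cf.~\cite{KO}); a proof is in the appendix.

\begin{lemma}\label{lem:support}
Let $g\in\clo_A$.
\begin{enumerate}[(a)]
\item The support of a single fractional polymorphism of $A$ generates $g$.
\item If $\opt_A(I)<\infty$, then $g$ applied to optimal solutions of $I$ gives
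an optimal solution of $I$.
\end{enumerate}
\end{lemma}

\subsection{Algebras and Absorption}

Algebras are written in bold, and are \emph{finite and idempotent} unless we say
otherwise. A \emph{subuniverse} is a non-empty subset closed under the
operations. By idempotence, every class of a congruence is a subuniverse. A
\emph{subquotient} is a homomorphic image of a subalgebra. Subquotients of
subquotients are again subquotients. An algebra is \emph{simple} if it has
exactly two congruences. A subset of a product is \emph{subdirect} if it
projects onto every factor, and \emph{irredundant} if none of its projections to
two distinct coordinates is the graph of a bijection.

\begin{definition}
An algebra has the \emph{fixed-point property} if each of its subquotients
$\alg S$ has an element that is fixed by all automorphisms of $\alg S$.
\end{definition}

Let $t$ be a term of arity at least two. A subuniverse $C$ of $\alg S$ is
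\emph{$t$-absorbing} if the value of $t$ lies in $C$ whenever at most one
argument lies outside $C$. It is \emph{$k$-absorbing} if it is $t$-absorbing for
some $k$-ary term $t$. Directly from the definition, being $t$-absorbing is
preserved by non-empty intersections, and by images and preimages under
surjective homomorphisms. We also need two well-known intersection properties.

\begin{lemma}\label{lem:helly}
Let $C_1,\dots,C_k$ be $t$-absorbing subuniverses of an algebra. They have a
common element if $t$ is binary, or if $t$ is ternary and every two of them
intersect.
\end{lemma}

\begin{proof}
Use induction on $k$. Let $r$ be the arity of $t$; there is nothing to prove if
$k<r$. Otherwise, for $i=1,\dots,r$ choose $a_i\in\bigcap_{j\neq i}C_j$. Then
$t(a_1,\dots,a_r)$ belongs to every $C_j$.
\end{proof}

An algebra is \emph{Taylor} if it has no two-element subquotient all of whose
operations are projections. It is an \emph{affine module} if its term operations
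are exactly the idempotent term operations $\sum_i r_ix_i$ of a module. We use
two results about Taylor algebras.

\begin{theorem}[{\cite[Theorem~4.1]{BK}}]\label{thm:cyclic}
A Taylor algebra $\alg S$ has a cyclic term operation of every prime arity
greater than $|S|$.
\end{theorem}

\begin{theorem}[\cite{BBBKZ}]\label{thm:types}
Let $\alg S$ be a simple Taylor algebra such that some finite power of $\alg S$
has a proper subuniverse that is subdirect and irredundant. Then $\alg S$ is an
affine module or has a proper $3$-absorbing subuniverse.
\end{theorem}

Theorem~\ref{thm:types} is a form of Zhuk's theorem on strong
subalgebras~\cite{ZhukStrong} for simple algebras. It combines Corollary~4.5,
Theorem~4.7, and Proposition~4.8 of~\cite{BBBKZ} with the fact that abelian
Taylor algebras are affine modules~\cite{HM}.

\subsection{The Core Algebra}

Let $\clo$ be a clone on $D$, not necessarily idempotent. Fix a unary
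$e\in\clo$ whose image $D'$ is as small as possible. After replacing $e$ by a
power, we may assume that $e$ is the identity on $D'$. The \emph{core algebra}
of $\clo$ has universe $D'$. Its operations are the restrictions to $D'$ of
those members of $\clo$ that preserve $D'$ and are idempotent on it. Our results
hold for any choice of $e$. The following standard lemma is proved in the
appendix.

\begin{lemma}\label{lem:core}
Let $\clo$ and $D'$ be as above.
\begin{enumerate}[(a)]
\item For every $g\in\clo$ there is a unary $v\in\clo$ such that
$v(D)\subseteq D'$ and $v(g(a,\dots,a))=a$ for all $a\in D'$.
\item The clone $\clo$ contains a symmetric (cyclic) operation of arity $m$ if
and only if its core algebra has a symmetric (cyclic) term operation of arity
$m$.
\end{enumerate}
\end{lemma}

\section{Basic Linear Programming Relaxation}\label{sec:blp}

We use the formulation from~\cite{KTZ}, the journal version of~\cite{TZ}, which
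handles infinite costs directly. For an instance $I$, the relaxation has a
variable $\mu_x(a)$ for each $x\in X$ and $a\in D$, and a variable
$\lambda_k(\bar a)$ for each constraint $k$ and each $\bar a\in\dom f_k$.
\begin{equation}\label{eq:blp}
\begin{array}{lll}
\min & \displaystyle\sum_k\sum_{\bar a\in\dom f_k}w_k\,f_k(\bar a)\,\lambda_k(\bar a) & \\[3ex]
\text{s.t.} & \displaystyle\sum_{\bar a:\,\bar a[j]=a}\lambda_k(\bar a)=\mu_{\bar x_k[j]}(a)
 & \qquad\forall k,\ 1\leq j\leq ar(f_k),\ a\in D\\[3ex]
 & \displaystyle\sum_{a\in D}\mu_x(a)=1 & \qquad\forall x\in X\\[3ex]
 & \lambda,\mu\geq0 &
\end{array}
\end{equation}
Its optimum is denoted by $\BLP(I,A)$, and is $\infty$ if the program is
infeasible. The integral points of~\eqref{eq:blp} are the solutions of finite
measure, so $\BLP(I,A)\leq\opt_A(I)$. BLP \emph{solves} VCSP$(A)$ if equality
holds for all $I$. The known characterisation is the following.

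\begin{theorem}[{\cite{TZ}, \cite[Theorems~1 and~2]{KTZ}}]\label{thm:ktz}
For a valued structure $A$, the following are equivalent:
\begin{enumerate}[(a)]
\item BLP solves VCSP$(A)$.
\item $A$ has symmetric fractional polymorphisms of all arities $m>1$.
\item For each $m>1$, an $m$-ary symmetric operation is generated by the support
of some fractional polymorphism of $A$.
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:support}(a), condition (c) says that $\clo_A$ contains
symmetric operations of all arities.

\section{Characterisation}\label{sec:char}

\begin{theorem}[Main]\label{thm:main}
Let $A$ be a valued structure on a domain of size $d\geq2$, and let $p$ be the
largest prime with $p\leq d$. The following are equivalent:
\begin{enumerate}[(i)]
\item BLP solves VCSP$(A)$.
\item For every $1<m\leq p$, $A$ has an $m$-ary symmetric fractional
polymorphism.
\item $\clo_A$ contains a cyclic operation of every prime arity at most $d$, and
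a symmetric operation of every arity at most $d/2$.
\item The core algebra of $\clo_A$ has the fixed-point property.
\item In every subquotient of the core algebra of $\clo_A$, any two
automorphisms have a common fixed point.
\end{enumerate}
\end{theorem}

The proof occupies this section. Theorem~\ref{thm:ktz} gives
(i)$\Rightarrow$(ii). Bertrand's postulate gives $p>d/2$, and hence
(ii)$\Rightarrow$(iii). The next lemma, together with Lemma~\ref{lem:core}(b),
gives (iii)$\Rightarrow$(iv).

\begin{lemma}\label{lem:small}
Let $\alg K$ be an algebra with at most $d$ elements. Assume that it has cyclic
term operations of all prime arities at most $d$ and symmetric term operations
of all arities at most $d/2$. Then $\alg K$ has the fixed-point property.
\end{lemma}

\begin{proof}
Let $\alg S$ be a subquotient with at least two elements. It inherits the term
operations in the hypothesis. We first show, by induction on the order of $g$,
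that every $g\in\Aut(\alg S)$ has a fixed point. This is clear for the identity.
Otherwise, let $q$ be a prime dividing the order of $g$, and note that
$q\leq|S|\leq d$. By induction, $g^q$ fixes some $a$. If $c$ is a $q$-ary cyclic
term operation, then $g$ fixes $c(a,ga,\dots,g^{q-1}a)$.

The number of orbits of $\Aut(\alg S)$ is the average number of fixed points of
its elements. Every element has at least one, and the identity has at least two,
so there are at least two orbits. One of them, say $\{a_1,\dots,a_m\}$, has size
$m\leq d/2$. If $s$ is an $m$-ary symmetric term operation, then
$s(a_1,\dots,a_m)$ is fixed by all automorphisms.
\end{proof}

The implication (iv)$\Rightarrow$(v) is trivial. For the converse we use the
fact that every finite simple group is generated by two elements~\cite{AG}. This
fact depends on the classification of finite simple groups, which is used
nowhere else in the paper.

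\begin{lemma}\label{lem:two}
If any two automorphisms of any subquotient of $\alg K$ have a common fixed
point, then $\alg K$ has the fixed-point property.
\end{lemma}

\begin{proof}
Otherwise, choose a subquotient $\alg S$ and a group $G\leq\Aut(\alg S)$ without
a fixed point, with $|G|$ as small as possible. Suppose that $G$ has a normal
subgroup $H$ other than $1$ and $G$. By minimality, the set $F$ of fixed points
of $H$ is non-empty, so it is a $G$-invariant subuniverse. The group induced by
$G$ on $F$ has order at most $|G/H|<|G|$ and no fixed point, a contradiction.
Thus $G$ is simple, and two generators of $G$ have no common fixed point.
\end{proof}

It remains to prove (iv)$\Rightarrow$(i). By Lemma~\ref{lem:core}(b),
Lemma~\ref{lem:support}(a), and Theorem~\ref{thm:ktz}, this follows from the
next theorem applied to the core algebra.

\begin{theorem}\label{thm:fix}
Let $\alg K$ be a finite idempotent algebra with the fixed-point property. Then
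every subalgebra $\alg B$ of a finite product of subquotients of $\alg K$ has an
element fixed by $\Aut(\alg B)$. In particular, $\alg K$ has symmetric term
operations of all arities.
\end{theorem}

We need one more lemma. It is related to the results on absorbing subdirect
relations in~\cite{BKW}, and the argument with walks in its proof is a familiar
one in absorption theory.

\begin{lemma}\label{lem:meet}
Let $Y$ be a non-empty finite set, and let $\alg S_y$, $y\in Y$, be Taylor
algebras without proper $2$-absorbing subuniverses. Let $\alg P$ be a subalgebra
of $\prod_{y\in Y}\alg S_y$ and let $t$ be a ternary term. If $R$ and $R'$ are
$t$-absorbing subuniverses of $\alg P$, both subdirect in $\prod_{y\in Y}S_y$,
then $R\cap R'$ is non-empty and subdirect.
\end{lemma}

\begin{proof}
We first show that \emph{if $R\cap R'$ is non-empty, then it is subdirect}. Fix
$y\in Y$ and let $C=\pr_y(R\cap R')$. Let $c\in C$ and $a\in S_y$. Choose
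$u\in R\cap R'$, $r\in R$, and $r'\in R'$ with $u_y=c$ and $r_y=r'_y=a$. Each of
the triples $(r,r',u)$ and $(u,u,r)$ has at least two entries in $R$ and at
least two in $R'$. So $t$ maps both into $R\cap R'$, and therefore
$t(a,a,c)\in C$ and $t(c,c,a)\in C$. Thus $C$ is absorbing with respect to the
binary term $t(x_1,x_1,x_2)$, which forces $C=S_y$.

We now prove that $R\cap R'\neq\emptyset$ by induction on $|Y|$. If $Y=\{y\}$,
then $R=R'=S_y$. Otherwise fix $y\in Y$, let $Z=Y\setminus\{y\}$, and write the
elements of $P$ as pairs $(u,a)$ with $u\in\pr_ZP$ and $a\in S_y$. Define a
digraph on $S_y$ by
\[
E=\{(a,a')\mid (u,a)\in R\text{ and }(u,a')\in R'\text{ for some }u\}.
\]
The set $E$ is closed under the operations of $\alg S_y^2$. It suffices to find
a loop in $E$.

The sets $\pr_ZR$ and $\pr_ZR'$ are subdirect and $t$-absorbing in $\pr_Z\alg P$,
so they intersect by induction. Hence $R$ intersects
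$R''=\{(u,a)\in P\mid u\in\pr_ZR'\}$. The set $R''$ is $t$-absorbing in
$\alg P$, and it is subdirect because it contains $R'$. By the first paragraph,
$\pr_y(R\cap R'')=S_y$. This means that every vertex has an outgoing edge in
$E$. So $E$ has a closed walk $a_0,a_1,\dots,a_k=a_0$, and by repeating it we
may assume that $k\geq2$.

Next, \emph{applying $t$ to two edges and one pair $(a,a)$, in any order, gives
an edge}. Indeed, let $u_1$ and $u_2$ witness the two edges, and choose $u_3$
with $(u_3,a)\in P$. Since $R$ and $R'$ are $t$-absorbing in $\alg P$, the value
of $t$ on $u_1,u_2,u_3$, taken in the same order, witnesses the new edge.

For $j=1,2,3$, form a sequence by writing $a_{j-1}$ twice in $a_0,\dots,a_k$.
The $j$th sequence pauses at step $j$ and follows an edge at every other step.
Applying $t$ to the three sequences therefore gives a closed walk of length
$k+1$ through $a_0$. Combining the walks of lengths $k$ and $k+1$, we get closed
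walks of all sufficiently large lengths. In particular, there is a closed walk
$b_0,\dots,b_{q-1},b_0$ of prime length $q>|S_y|$. Let $c$ be a $q$-ary cyclic
term operation of $\alg S_y$, given by Theorem~\ref{thm:cyclic}. Then
$(c(b_0,\dots,b_{q-1}),\,c(b_1,\dots,b_{q-1},b_0))$ is a loop in $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fix}]
The $m$-ary term operations of $\alg K$ form a subalgebra of $\alg K^{K^m}$.
Permutations of the variables act on it as automorphisms, and a common fixed
point is a symmetric operation. So the second assertion follows from the first.

Let $\mathcal P_n$ be the class of algebras that embed into a finite product of
subquotients of $\alg K$, each with at most $n$ elements. Suppose that the first
assertion fails. Choose a counterexample $\alg B\in\mathcal P_n$ with $n$
minimal and, subject to this, with $|B|$ minimal. Then $|B|>1$ and $n>1$. Let
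$G=\Aut(\alg B)$. Every action of $G$ by automorphisms on a member of
$\mathcal P_{n-1}$, or on a member of $\mathcal P_n$ smaller than $\alg B$, has
a fixed point. In particular:
\begin{enumerate}[(a)]
\item No proper subuniverse of $\alg B$ is $G$-invariant.
\end{enumerate}

\medskip
\noindent\emph{Simple coordinates.}
Some coordinate projection of $\alg B$ is not constant, and its image has a
simple quotient $\alg S$. So $\alg B$ has a maximal congruence whose quotient
$\alg S$ is a subquotient of $\alg K$ with $2\leq|S|\leq n$. Let $\theta_x$,
$x\in X$, be the distinct images of this congruence under $G$. The group $G$
acts transitively on $X$ by $g\theta_x=\theta_{gx}$. Put
$\alg S_x=\alg B/\theta_x\cong\alg S$, and write $b_x$ for the $\theta_x$-class
of $b\in B$. Each $g\in G$ induces isomorphisms $\alg S_x\to\alg S_{gx}$, given
by $g\cdot b_x=(gb)_{gx}$.

The congruence $\theta=\bigcap_x\theta_x$ is $G$-invariant, and
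$\alg B/\theta\in\mathcal P_n$. If $\theta$ were not the equality relation, then
$G$ would fix an element of the smaller algebra $\alg B/\theta$. This element
would be a proper $G$-invariant subuniverse of $\alg B$, contrary to (a). Hence
we may regard $\alg B$ as a subdirect subalgebra of $\prod_{x\in X}\alg S_x$. It
is irredundant because the $\theta_x$ are distinct. Moreover, two distinct
maximal congruences generate the full equivalence relation, which gives:
\begin{enumerate}[(a)]\setcounter{enumi}{1}
\item If $x\neq y$, then no proper non-empty subset of $B$ is both a union of
$\theta_x$-classes and a union of $\theta_y$-classes.
\end{enumerate}

\medskip
\noindent\emph{Boxes.}
A \emph{box} is a product $\prod_{x\in X}T_x$ of non-empty sets
$T_x\subseteq S_x$. It is \emph{invariant} if $g\cdot T_x=T_{gx}$ for all $g$
and $x$. We claim:
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item $B$ contains no invariant box.
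\end{enumerate}
Suppose that it does. If all coordinates except $x$ are fixed, then by
idempotence the values at $x$ that give an element of $B$ form a set closed
under the operations. Hence we can replace the sets $T_x$, one at a time, by the
subuniverses they generate, without leaving $B$. The resulting box is again
invariant. Fix $x_0\in X$. The stabiliser of $x_0$ acts by automorphisms on the
subalgebra with universe $T_{x_0}$, which is a subquotient of $\alg K$. So it
fixes some $a\in T_{x_0}$. The rule $b_{gx_0}=g\cdot a$ therefore defines an
element $b$ of the box. This element of $B$ is fixed by $G$, a contradiction.

\medskip
\noindent\emph{Absorption.}
The algebra $\alg S$ is Taylor, since a two-element algebra with only
projections has an automorphism without fixed points. It is not an affine
module, since a non-zero translation would be such an automorphism. By (c), $B$
is not the whole product $\prod_xS_x$; in particular, $|X|\geq2$.
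Theorem~\ref{thm:types} now gives a ternary term $t$ such that $\alg S$ has a
proper $t$-absorbing subuniverse. For $C\subseteq S_x$, write
$B[x,C]=\{b\in B\mid b_x\in C\}$.

The algebra $\alg S$ has no proper $2$-absorbing subuniverse. For suppose that
it has one, with respect to a binary term $s$. By Lemma~\ref{lem:helly}, each
$\alg S_x$ has a least $s$-absorbing subuniverse $M_x$. It is proper, and
$g\cdot M_x=M_{gx}$. The sets $B[x,M_x]$ are $s$-absorbing in $\alg B$, so their
intersection is non-empty by Lemma~\ref{lem:helly}. This intersection
contradicts (a).

Consider all pairs $(x,C)$ in which $C$ is a proper $t$-absorbing subuniverse of
$\alg S_x$. Let $V$ be the set of those pairs for which $|B[x,C]|$ is largest.
The group $G$ acts on $V$ by $g(x,C)=(gx,g\cdot C)$, so every $x\in X$ occurs in
a pair of $V$. We claim:
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item If $(x,C)\in V$ and $y\neq x$, then $\pr_yB[x,C]=S_y$.
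\end{enumerate}
Indeed, $C'=\pr_yB[x,C]$ is $t$-absorbing in $\alg S_y$, and
$B[x,C]\subseteq B[y,C']$. If $C'$ were proper, then the choice of $V$ would
give $B[x,C]=B[y,C']$, contrary to (b).

\medskip
\noindent\emph{Splitting the coordinates.}
We now take one copy of the coordinate $x$ for each pair $(x,C)\in V$. For a
tuple $w\in\prod_{(x,C)\in V}S_x$, let $T_x(w)=\{w(x,C)\mid(x,C)\in V\}$. Define
\[
W=\Big\{w\in\prod_{(x,C)\in V}S_x\ \Big|\ \prod_{x\in X}T_x(w)\subseteq B\Big\}.
\]
Equivalently, $w\in W$ if every choice of one pair $(x,C_x)\in V$ for each $x$
gives a tuple $(w(x,C_x))_{x\in X}$ in $B$. Hence $W$ is closed under the
operations. Each $b\in B$ gives an element $w^b\in W$ with $w^b(x,C)=b_x$, so
$W$ is the universe of a subdirect subalgebra $\alg W$. For $(x,C)\in V$, the
set
\[
W_{x,C}=\{w\in W\mid w(x,C)\in C\}
\]
is therefore a $t$-absorbing subuniverse of $\alg W$. We show that any two of
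these sets intersect.

Let $(x,C),(y,C')\in V$ with $x\neq y$. By (d), there is $b\in B$ with
$b_x\in C$ and $b_y\in C'$. Then $w^b\in W_{x,C}\cap W_{y,C'}$.

Now let $(x,C),(x,C')\in V$ with $C\neq C'$, and put $Y=X\setminus\{x\}$. The
sets $\pr_YB[x,C]$ and $\pr_YB[x,C']$ are $t$-absorbing in $\pr_Y\alg B$, and
they are subdirect by (d). By Lemma~\ref{lem:meet}, they intersect. So there are
$b,b'\in B$ that agree on $Y$ and satisfy $b_x\in C$ and $b'_x\in C'$. Let $w$
be obtained from $w^b$ by changing the entry at $(x,C')$ to $b'_x$. Its box is
$\{b,b'\}\subseteq B$, so $w\in W_{x,C}\cap W_{x,C'}$.

By Lemma~\ref{lem:helly}, the set $W'=\bigcap_{(x,C)\in V}W_{x,C}$ is non-empty.
It is a subuniverse of the product of the algebras $\alg C$ for $(x,C)\in V$.
Each of these is a subquotient of $\alg K$ with fewer than $n$ elements, so
$\alg W'\in\mathcal P_{n-1}$. Let $G$ act by
\[
(gw)(gx,g\cdot C)=g\cdot w(x,C).
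\]
Then $T_{gx}(gw)=g\cdot T_x(w)$, so the box of $gw$ is the image under $g$ of
the box of $w$. It follows that $G$ preserves $W'$ and acts on $\alg W'$ by
automorphisms. By the minimality of $n$, it fixes some $w\in W'$. The box
$\prod_xT_x(w)$ is then invariant and contained in $B$, which contradicts (c).
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. The same arguments settle
the two algebraic problems mentioned in the introduction.

\begin{corollary}\label{cor:alg}
\leavevmode
\begin{enumerate}[(a)]
\item A clone on $d\geq2$ elements that contains symmetric operations of all
arities up to the largest prime $p\leq d$ contains symmetric operations of all
arities.
\item A finite idempotent algebra has symmetric term operations of all arities
if and only if none of its subquotients has two automorphisms without a common
fixed point.
\end{enumerate}
\end{corollary}

\begin{proof}
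For (a), apply Lemma~\ref{lem:small} and Theorem~\ref{thm:fix} to the core
algebra, and use Lemma~\ref{lem:core}(b). For (b), one direction is
Lemma~\ref{lem:small}, and the other is Lemma~\ref{lem:two} followed by
Theorem~\ref{thm:fix}.
\end{proof}

\begin{remark}
Idempotence is necessary in (b). Consider the algebra on three elements whose
operations are the six permutations. It is simple and has no proper subuniverse
and no non-trivial automorphism, yet it has no binary symmetric term operation.
\end{remark}

\section{Recognising the Languages Solved by BLP}\label{sec:meta}

In this section the language is the input. It is given by listing $D$ and, for
each cost function $f$, the tuples of $\dom f$ with their costs in binary. Let
$N$ be the size of this description. Languages with $d=1$ are solved by BLP, so
we assume that $d\geq2$.

\begin{theorem}\label{thm:meta}
Whether BLP solves VCSP$(A)$ can be decided in time $N^{O(d)}$. The problem is
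EXPTIME-complete, even if $A$ is required to consist of relations of arity at
most three.
\end{theorem}

Condition (ii) of Theorem~\ref{thm:main} is a finite family of linear programs,
so decidability is immediate. These programs can have doubly exponentially many
variables, however. We solve their duals by the ellipsoid method, with BLP
itself as a separation oracle that may fail. This idea is taken from
Kolmogorov~\cite{Kol}. The oracle is a version of the self-reduction
in~\cite{TZ,KTZ} (the proof is in the appendix).

\begin{lemma}\label{lem:round}
There is an algorithm that, given $A$ and $I$ with $\BLP(I,A)<\infty$, either
returns a solution of measure $\BLP(I,A)$ or fails. It runs in time $2^d$ times
a polynomial in the size of the input, and it never fails if BLP solves
VCSP$(A)$.
\end{lemma}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:meta}]
Fix $1<m\leq p$. Let $X$ be the set of multisets of $m$ elements of $D$, so that
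symmetric $m$-ary operations are maps $g:X\to D$. Let $L$ be the set of all
$k=(f,\bar a_1,\dots,\bar a_m)$ with $\bar a_1,\dots,\bar a_m\in\dom f$. For
such a $k$, put $f_k=f$ and $\gamma_k=\frac1m\sum_if(\bar a_i)$, and let
$\bar x_k[j]$ be the multiset of the entries $\bar a_1[j],\dots,\bar a_m[j]$.
Both $X$ and $L$ have size $N^{O(d)}$.

Let $\Omega$ be the set of maps $g:X\to D$ with $f_k(g(\bar x_k))<\infty$ for
all $k\in L$. For $g\in\Omega$, define $c_g\in\mathbb Q^L$ by
$c_g(k)=f_k(g(\bar x_k))-\gamma_k$. By~\eqref{eq:fpol}, $A$ has an $m$-ary
symmetric fractional polymorphism if and only if some convex combination of the
vectors $c_g$ has no positive entry. By Farkas' Lemma, there is no such
combination if and only if some $y\geq0$ satisfies $c_g\cdot y>0$ for all
$g\in\Omega$. Such a $y$ can be perturbed and scaled. Hence the fractional
polymorphism exists if and only if the polyhedron
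\[
Q_m=\{y\in\mathbb R^L\mid y_k\geq1\text{ for all }k\in L,\ \
c_g\cdot y\geq1\text{ for all }g\in\Omega\}
\]
is empty. Each of these inequalities has encoding size $N^{O(d)}$. Given a
strong separation oracle, the ellipsoid method therefore decides whether $Q_m$
is empty in time $N^{O(d)}$, counting oracle calls as single
steps~\cite[Section~6.4]{GLS}.

We answer a rational query $y$ as follows. If $y_k<1$ for some $k$, we return
the inequality $y_k\geq1$. Otherwise, let $I_y$ be the instance on $X$ with
constraints $(y_k,f_k,\bar x_k)$, $k\in L$. Take $\mu_x$ to be the distribution
of a uniformly random member of the multiset $x$, and $\lambda_k$ to be that of
a uniformly random member of the list $\bar a_1,\dots,\bar a_m$. This is a
feasible point of~\eqref{eq:blp}, so $\BLP(I_y,A)\leq\sum_ky_k\gamma_k$. Run the
algorithm of Lemma~\ref{lem:round} on $I_y$. If it fails, then BLP does not
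solve VCSP$(A)$, and we stop and reject. Otherwise it returns $g\in\Omega$ with
$c_g\cdot y\leq0$, and we return the violated inequality $c_g\cdot y\geq1$.

Every answer given is a correct answer of a separation oracle. So in time
$N^{O(d)}$ we either reject correctly or learn whether $Q_m$ is empty. We accept
if $Q_m$ is found to be empty for all $1<m\leq p$, and reject otherwise. This is
correct by Theorem~\ref{thm:main}.
\end{proof}

For the lower bound we use tree automata. A deterministic bottom-up tree
automaton over a ranked alphabet has a finite set $Q$ of states, a set of
accepting states, and a transition function $Q^r\to Q$ for each symbol of rank
$r$. It accepts a tree if the tree evaluates to an accepting state. It is
EXPTIME-complete to decide whether a given list of such automata accept a common
tree~\cite{Veanes}. The usual binary encoding of trees allows us to assume that
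all ranks are at most two.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:meta}]
By repeating automata, we may assume that their number is a prime $\ell$. We
index them by $i\in\mathbb Z_\ell$ and take their state sets $Q_i$ to be
disjoint. By adding a unary symbol that marks the root, we may assume that the
$i$th automaton has a single accepting state $q_i$. Let $\sigma_i$ be its
transition function for the symbol $\sigma$.

Let $D=\{\top\}\cup\bigcup_iQ_i$, where $\top$ is a new element. The language
$A$ has a binary relation $Z$, and a relation $R_\sigma$ for each symbol
$\sigma$, say of rank $r$:
\begin{align*}
Z&=\{(q_i,q_{i+1})\mid i\in\mathbb Z_\ell\}\ \cup\ (\{\top\}\times D),\\
R_\sigma&=\{(\bar a,\sigma_i(\bar a))\mid i\in\mathbb Z_\ell,\ \bar a\in Q_i^r\}\ \cup\
\{(\bar a,b)\in D^r\times D\mid\top\text{ occurs in }\bar a\}.
\end{align*}
It can be constructed in polynomial time. We call the last variable of a
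constraint its \emph{output} and the others its \emph{inputs}. We show that BLP
solves VCSP$(A)$ if and only if the automata accept no common tree. This
suffices, as EXPTIME is closed under complement.

Suppose that they accept a common tree. Take a variable for each node. For each
node labelled $\sigma$, impose $R_\sigma$ with the children as inputs and the
node as output. Finally, impose $Z(x,x)$ on the root $x$. The average of the
$\ell$ runs, together with the uniform distribution on the pairs
$(q_i,q_{i+1})$, is a feasible point of~\eqref{eq:blp}. In a solution of finite
measure, induction from the leaves shows that no variable takes the value
$\top$. But $Z(x,x)$ forces $x$ to take this value. So BLP does not solve
VCSP$(A)$.

Suppose now that they accept no common tree. Let $(\lambda,\mu)$ be a feasible
point of~\eqref{eq:blp} for some instance. We must find a solution that
satisfies all constraints. Call a variable $x$ \emph{regular} if the following
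hold:
\begin{itemize}
\item $\supp(\mu_x)$ does not contain $\top$, and contains at most one state
from each $Q_i$;
\item if it contains a state from every $Q_i$, then these states are the values
of one tree in the $\ell$ automata.
\end{itemize}
For regular $x$, write $\supp(\mu_x)=\{s_x(i)\mid i\in J_x\}$, where
$\emptyset\neq J_x\subseteq\mathbb Z_\ell$ and $s_x(i)\in Q_i$.

Consider a constraint $k$ all of whose inputs are regular. The tuples in
$\supp(\lambda_k)$ then lie in the first part of the definition of its relation,
and they project onto the supports of its variables. There are two cases.
\begin{itemize}
\item The constraint is $R_\sigma(x_1,\dots,x_r,y)$. Then $y$ is regular,
$J_{x_j}=J_y$ for all $j$, and $s_y(i)=\sigma_i(s_{x_1}(i),\dots,s_{x_r}(i))$
for all $i\in J_y$.
\item The constraint is $Z(x,y)$. Then $s_x(i)=q_i$ for all $i\in J_x$. Since no
common tree is accepted, $J_x\neq\mathbb Z_\ell$. Hence $y$ is regular,
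$J_y=J_x+1$, and $s_y(i)=q_i$ for all $i\in J_y$.
\end{itemize}

Since $\ell$ is prime, $\mathbb Z_\ell$ acts freely by translation on its
non-empty proper subsets. We can therefore choose $\sel(J)\in J$ for every
non-empty $J\subseteq\mathbb Z_\ell$ in such a way that
$\sel(J+1)=\sel(J)+1$ whenever $J\neq\mathbb Z_\ell$. Put $h(x)=s_x(\sel(J_x))$
if $x$ is regular, and $h(x)=\top$ otherwise. A constraint with an input that is
not regular is satisfied because this input has the value $\top$. All other
constraints are satisfied by the two cases above.
\end{proof}

\section{Examples}\label{sec:ex}

The first example shows that the bound in Theorem~\ref{thm:main} is optimal. It
adapts examples from~\cite{KTZ,BM}.

\begin{example}\label{ex:cycle}
Let $D=\{0,\dots,d-1\}$ and let $q\leq d$ be a prime. Let $A$ consist of the
relation $R=\{(a,a+1\bmod q)\mid0\leq a<q\}$. If $q$ does not divide $m$, then
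$m^{-1}(a_1+\dots+a_m)\bmod q$ is a symmetric operation that preserves $R$.
Giving it weight one, we get an $m$-ary symmetric fractional polymorphism.
However, the instance with the single constraint $R(x,x)$ has BLP value $0$ and
optimum $\infty$. Thus no prime arity can be omitted from (ii) or (iii). Taking
$q=p$ shows that the bound $p$ cannot be lowered for any $d$.
\end{example}

\begin{example}\label{ex:cyclic}
Cyclic operations of arities $2$ and $3$ generate symmetric operations of all
arities up to $4$~\cite{CK}. By (iii), a language on $d\leq9$ elements is
therefore solved by BLP if and only if its support clone has cyclic operations
of all prime arities at most $d$. On larger domains the symmetric operations in
(iii) cannot always be dropped. Carvalho and Krokhin~\cite{CK} give a structure
on $21$ elements with cyclic polymorphisms of all arities and no symmetric
polymorphism of arity $5$.
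\end{example}

\begin{example}
Let $g$ be an idempotent operation in the support of a fractional polymorphism
of $A$. If the algebra $(D;g)$ has the fixed-point property, then BLP solves
VCSP$(A)$ by Theorems~\ref{thm:fix} and~\ref{thm:ktz}. This can be checked from
the table of $g$, without constructing any symmetric operation. For instance, a
subquotient of a semilattice is a semilattice, and its least element is fixed by
all automorphisms. This recovers the results of~\cite{TZ} on submodularity on
lattices, $k$-submodularity, and tree-submodularity.
\end{example}

\section{Conclusions}

We have shown that exactness of BLP for a general-valued language is determined
by its symmetric fractional polymorphisms of arity at most the largest prime not
exceeding the domain size. This bound is optimal, and the resulting decision
problem is EXPTIME-complete.

Our hardness proof concerns languages given by their cost functions. It leaves
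open the complexity of testing the fixed-point property for an idempotent
algebra given by its operation tables. We also do not know the smallest domain
on which cyclic operations of all arities fail to guarantee that BLP is exact.
By Example~\ref{ex:cyclic}, its size lies between $10$ and $21$.

\begin{thebibliography}{99}

\bibitem{AG} M.~Aschbacher and R.~Guralnick. Some applications of the first
cohomology group. \emph{J. Algebra}, 90:446--460, 1984.

\bibitem{BBBKZ} L.~Barto, Z.~Brady, A.~Bulatov, M.~Kozik, and D.~Zhuk. Unifying
the three algebraic approaches to the CSP via minimal Taylor algebras.
\emph{TheoretiCS}, 3, Article~14, 2024. arXiv:2104.11808.

\bibitem{BK} L.~Barto and M.~Kozik. Absorbing subalgebras, cyclic terms, and the
constraint satisfaction problem. \emph{Log. Methods Comput. Sci.}, 8(1), 2012.

\bibitem{BKMMN} L.~Barto, M.~Kozik, M.~Mar\'oti, R.~McKenzie, and T.~Niven.
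Congruence modularity implies cyclic terms for finite algebras. \emph{Algebra
Universalis}, 61:365--380, 2009.

\bibitem{BKW} L.~Barto, M.~Kozik, and R.~Willard. Near unanimity constraints
have bounded pathwidth duality. In \emph{Proc. LICS}, 2012.

\bibitem{BM} Z.~Brady and H.~Mui. Symmetric operations on domains of size at
most 4. arXiv:2102.07329, 2021.

\bibitem{Bulatov} A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In
\emph{Proc. FOCS}, 2017.

\bibitem{CK} C.~Carvalho and A.~Krokhin. On algebras with many symmetric
operations. \emph{Internat. J. Algebra Comput.}, 26, 2016. arXiv:1406.5061.

\bibitem{CL} H.~Chen and B.~Larose. Asking the metaquestions in constraint
tractability. \emph{ACM Trans. Comput. Theory}, 9(3), 2017.

\bibitem{FV} T.~Feder and M.~Y. Vardi. The computational structure of monotone
monadic SNP and constraint satisfaction: a study through Datalog and group
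theory. \emph{SIAM J. Comput.}, 28(1):57--104, 1998.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric
Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HM} D.~Hobby and R.~McKenzie. \emph{The Structure of Finite Algebras}.
Contemporary Mathematics 76, AMS, 1988.

\bibitem{Kol} V.~Kolmogorov. Testing the complexity of a valued CSP language. In
\emph{Proc. ICALP}, 2019. arXiv:1803.02289.

\bibitem{KKR} V.~Kolmogorov, A.~Krokhin, and M.~Rol\'inek. The complexity of
general-valued CSPs. \emph{SIAM J. Comput.}, 46(3):1087--1110, 2017.

\bibitem{KTZ} V.~Kolmogorov, J.~Thapper, and S.~\v{Z}ivn\'y. The power of linear
programming for general-valued CSPs. \emph{SIAM J. Comput.}, 44(1):1--36, 2015.
arXiv:1311.4219.

\bibitem{KO} M.~Kozik and J.~Ochremiak. Algebraic properties of valued
constraint satisfaction problem. In \emph{Proc. ICALP}, 2015.

\bibitem{Kun} G.~Kun, R.~O'Donnell, S.~Tamaki, Y.~Yoshida, and Y.~Zhou. Linear
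programming, width-1 CSPs, and robust satisfaction. In \emph{Proc. ITCS}, 2012.

\bibitem{Lar} A.~Larrauri. Ineffectiveness for search and undecidability of PCSP
meta-problems. arXiv:2504.04639, 2025.

\bibitem{MS} S.~Meyer and F.~Starke. Finite simple groups in the primitive
positive constructability poset. Preprint, 2024.

\bibitem{TZ} J.~Thapper and S.~\v{Z}ivn\'y. The power of linear programming for
valued CSPs. In \emph{Proc. FOCS}, pages 669--678, 2012.

\bibitem{Veanes} M.~Veanes. On computational complexity of basic decision
problems of finite tree automata. UPMAIL Technical Report 133, Uppsala
University, 1997.

\bibitem{ZhukJACM} D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J.
ACM}, 67(5), 2020.

\bibitem{ZhukStrong} D.~Zhuk. Strong subalgebras and the constraint satisfaction
problem. \emph{J. Mult.-Valued Logic Soft Comput.}, 36, 2021. arXiv:2005.00593.

\end{thebibliography}

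\appendix

\section{Proofs of Lemmas~\ref{lem:support} and~\ref{lem:core}}

\begin{proof}[Proof of Lemma~\ref{lem:support}]
(a) The operation $g$ is generated by the supports of finitely many fractional
polymorphisms $\omega_1,\dots,\omega_k$, of arities $m_1,\dots,m_k$. Let
$M\geq2$ be an upper bound on these arities. Choose $j\in\{1,\dots,k\}$
uniformly, choose $h$ according to $\omega_j$, and choose
$i_1,\dots,i_{m_j}\in\{1,\dots,M\}$ uniformly and independently. Let $\omega$ be
the distribution of the operation
$(x_1,\dots,x_M)\mapsto h(x_{i_1},\dots,x_{i_{m_j}})$.
Averaging~\eqref{eq:fpol} over $j$ and the indices shows that $\omega$ is a
fractional polymorphism. Its support contains every $h\in\supp(\omega_j)$ with
dummy arguments added, so it generates $g$.

(b) Let $\omega$ be an $m$-ary fractional polymorphism and let $h_1,\dots,h_m$
be optimal solutions. By~\eqref{eq:fpol}, if $g'$ is chosen according to
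$\omega$, then the expected measure of $g'(h_1,\dots,h_m)$ is at most
$\opt_A(I)$. So this solution is optimal for every $g'\in\supp(\omega)$. The
operations that preserve the set of optimal solutions form a clone, which
therefore contains $\clo_A$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
(a) Let $u(a)=e(g(a,\dots,a))$. The image of $u\circ e\in\clo$ is contained in
$D'$, so it equals $D'$ by minimality. Hence $u$ permutes $D'$, and $u^k$ is the
identity on $D'$ for some $k\geq1$. Take $v=u^{k-1}\circ e$.

(b) If $g\in\clo$ is symmetric or cyclic, then so is $v\circ g$, and this
operation restricts to an operation of the core algebra. Conversely, every term
operation of the core algebra is the restriction of some $g\in\clo$. If the
restriction is symmetric or cyclic, then so is $g(e(x_1),\dots,e(x_m))$.
\end{proof}

\section{Proof of Lemma~\ref{lem:round}}

\begin{proof}
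To \emph{pin} a variable $x$ to a value $a$ means to add the equation
$\mu_x(a)=1$ to~\eqref{eq:blp}. The algorithm makes one attempt for each
non-empty set $D_0\subseteq D$. In this attempt it goes through the variables in
order. It pins each of them to some value in $D_0$ for which the optimum, with
all pins so far, is still $\BLP(I,A)$. The attempt is abandoned if there is no
such value. If all variables get pinned, then the pins form a solution of
measure $\BLP(I,A)$, which is returned. The algorithm fails if all attempts are
abandoned. It solves at most $2^d\cdot d\cdot|X|+1$ linear programs, which gives
the running time.

Assume that BLP solves VCSP$(A)$. We show that the attempt succeeds when $D_0$
is the universe $D'$ of the core algebra of $\clo_A$. Suppose that the pins
$\alpha:X'\to D'$, where $X'\subseteq X$, leave the optimum unchanged. It
suffices to find an optimal solution $h:X\to D'$ of $I$ that extends $\alpha$,
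since the next variable $x$ can then be pinned to $h(x)$.

Take a rational optimal point $(\lambda,\mu)$ of the pinned program, with common
denominator $M\geq2$. By Theorem~\ref{thm:ktz}, $A$ has an $M$-ary symmetric
fractional polymorphism $\omega$. For $g\in\supp(\omega)$, let $h_g(x)$ be the
value of $g$ on the multiset that contains each $a\in D$ exactly $M\mu_x(a)$
times. For a constraint $k$, let $\bar a_1,\dots,\bar a_M$ list each
$\bar a\in\dom f_k$ exactly $M\lambda_k(\bar a)$ times. Since $g$ is symmetric,
$h_g(\bar x_k)=g(\bar a_1,\dots,\bar a_M)$. By~\eqref{eq:fpol}, the expected
measure of $h_g$ is at most $\BLP(I,A)=\opt_A(I)$. Hence every $h_g$ is optimal.

Fix $g\in\supp(\omega)$ and take $v$ from Lemma~\ref{lem:core}(a). The solution
$h=v\circ h_g$ takes values in $D'$, and it is optimal by
Lemma~\ref{lem:support}(b). For $x\in X'$ we have
$h(x)=v(g(\alpha(x),\dots,\alpha(x)))=\alpha(x)$, as required.
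\end{proof}

\end{document}
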